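# The Hodge conjecture for hypersurfaces outside loci of large codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Hodge class on a smooth hypersurface of large degree $d$ in $\mathbb P^{2k+1}$ is algebraic whenever its Hodge locus has codimension at most $\varepsilon d^{k+3}$. For fourfolds of degree at least $8$, this covers every codimension up to $1/224$ of the dimension of the parameter space. Any improvement of the exponent would prove the Hodge conjecture for all hypersurface fourfolds. The result follows from a support theorem with optimal exponents, valid for hypersurfaces in any smooth projective variety. We also obtain cases of the generalized Hodge and Green–Griffiths conjectures, finiteness of Noether–Lefschetz components up to cubic codimension, a conjecture of Otwinowska, and a big monodromy theorem for subfamilies.

## 1. Introduction

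Let $Y\subset\mathbb P^h$ be a smooth connected complex projective variety of dimension $n+1\ge2$. Put
$$R_j=H^0(Y,\mathcal O(j)),\qquad M_j=H^0(Y,\omega_Y(j)).$$
Let $U_d\subset R_d$ be the set of equations $f$ of smooth hypersurfaces $X_f$. Its dimension has order $d^{n+1}$.

For $\lambda\in F^pH^n(X_f,\mathbb C)$, write $\lambda_g$ for its flat transport to nearby $g$, and define
$$c_p(\lambda)=\operatorname{codim}_f\{g\in U_d:\lambda_g\in F^p\}.$$
This is the codimension of the largest component through $f$. Clearly $c_1\le c_p$ for $p\ge1$.

When $n=2k$, a *Hodge locus* is the image in $U_d$ of an irreducible component of the space of pairs $(f,\lambda)$ with $\lambda$ a rational Hodge class of degree $n$. Hodge loci are algebraic [CDK]. We give them their reduced structure.

Schnell [Sch] studies the cohomology of the family $X_f$ through the $\mathcal D$-module of residues $\operatorname{Res}(\omega/f^j)$, with a view to Noether–Lefschetz loci and normal functions. The question behind both subjects is whether a class that persists as a Hodge class comes from geometry. We answer it for all classes that persist on a sufficiently large locus.

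### Previous results

For surfaces in $\mathbb P^3$, Green [Gr] and Voisin [Vo1] classified the Noether–Lefschetz components of codimension at most $2d-7$.

To my knowledge, the strongest general result is due to Otwinowska [Ot1, Ot2]. Suppose that $n=2k$ and $c_k(\lambda)\le b\,d^k/k!$. She proves that a vanishing class $\lambda$ is a combination of algebraic classes modulo $H^n(Y)$, provided that
$$d\ge Cb^a,\qquad a=2^{h^0(\mathcal O_Y(1))-1}.$$
This reaches codimension $O(d^{k+1/a})$. For fourfolds in $\mathbb P^5$ it gives $O(d^{2+1/32})$, in a space of dimension about $d^5/120$. She conjectured that $d\ge Cb$ suffices, which would reach order $d^{k+1}$.

Villaflor [Vi] treats the components of smallest codimension through the Fermat point. Baldi, Klingler and Ullmo [BKU1, BKU2] prove non-density theorems for Hodge loci, which do not address algebraicity of the classes.

### New results

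Say that $\lambda$ is *supported on $Z\subset X_f$ modulo $Y$* if $\lambda-\eta|_{X_f}$ vanishes on $X_f\setminus Z$ for some $\eta\in H^n(Y,\mathbb C)$. If $\lambda$ is rational, then $\eta$ can be chosen rational. Throughout,
$$e=\lfloor (d-1)/2\rfloor .$$

**Theorem A (supports).** *There are $\varepsilon>0$ and $d_0$, depending only on $Y\subset\mathbb P^h$, with the following property. Let $d\ge d_0$ and $\lfloor n/2\rfloor\le r\le n-1$. If $\lambda\in F^1H^n(X_f,\mathbb C)$ satisfies*
$$c_1(\lambda)\le\varepsilon d^{r+2},$$
*then $\lambda$ is supported modulo $Y$ on a closed algebraic subset of dimension at most $r$. This subset is cut out in $X_f$ by sections of degree $e$.*

In B, C and D, $\varepsilon$ is this constant, and $d\ge d_0$ unless an explicit range is given.

**Theorem B (Hodge conjecture).** *Let $n=2k\ge4$, and assume that the Hodge classes of degree $2k$ on $Y$ are algebraic. Then every Hodge class $\lambda\in H^{2k}(X_f,\mathbb Q)$ with $c_k(\lambda)\le\varepsilon d^{k+3}$ is algebraic.*

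*For $Y=\mathbb P^{2k+1}$ and $d\ge\max(8,2k+2)$, it suffices that*
$$c_k(\lambda)<\frac1{2k+3}\binom{e+k+3}{k+3}.$$
*In particular, for $d\ge8$, the Hodge conjecture holds for smooth fourfolds of degree $d$ in $\mathbb P^5$ outside a countable union of subvarieties of codimension greater than $\frac1{224}\dim U_d$.*

The next statement reaches a positive proportion of $\dim U_d$ in every dimension. Recall that the vanishing cohomology of $X_f$ is the orthogonal complement of $H^n(Y)$.

**Corollary C.**

1. *Let $Y=\mathbb P^{n+1}$. A sub-Hodge structure of $H^n(X_f,\mathbb Q)$ that stays in $F^1$ along a germ of codimension at most $\varepsilon d^{n+1}$ is supported on a divisor, as the generalized Hodge conjecture predicts.*
2. *Let $Y$ be arbitrary and $n=2k$. Let $\lambda\ne0$ be a vanishing Hodge class with $c_k(\lambda)\le\varepsilon d^{n+1}$. Then its normal function on $|\mathcal O_{X_f}(m)|$ is singular for $m\gg0$, as the Green–Griffiths conjecture [GG, BFNP] predicts.*

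**Theorem D (finiteness).** *For $n=2k$, there are only finitely many Hodge loci of codimension at most $\varepsilon d^{k+2}$. For surfaces of degree $d\ge14$ in $\mathbb P^3$, only finitely many Noether–Lefschetz components have codimension at most $d^3/240$.*

There are infinitely many components of the maximal codimension $\binom{d-1}3$ [CHM]. Harris conjectured that only finitely many have smaller codimension, and Voisin [Vo2] disproved this. Theorem D shows that the threshold for finiteness, asked about in [Da], has order $d^3$.

**Theorem E (Otwinowska's conjecture).** *For every $\theta>0$ there is $C=C(Y,\mathcal O(1),\theta)$ with the following property. Let $1\le p\le n/2$, $b\ge1$ and $d\ge Cb$. Suppose that a nonzero vanishing class $\lambda\in F^p$ satisfies $c_p(\lambda)\le b\,d^p/p!$. Then $n=2p$, and modulo $H^n(Y)$ the class $\lambda$ is a complex combination of $p$-dimensional subvarieties of $X_f$ of total degree at most $(1+\theta)b$.*

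**Theorem F (big monodromy).** *Let $Y=\mathbb P^{n+1}$. There is $\varepsilon'=\varepsilon'(n)>0$ such that the following holds for large $d$. Let $S\subset U_d$ be an irreducible algebraic subvariety of codimension at most $\varepsilon'd^{n+1}$, and let $f\in S$ be very general. Let $N\subset H^n(X_f,\mathbb Q)$ consist of the classes supported on divisors, and put $V=N^\perp$. Then the connected algebraic monodromy group of the smooth locus of $S$ acts on $V$ as the full group $SO(V)$ for $n$ even, and $Sp(V)$ for $n$ odd.*

For $S=U_d$ this is the theorem of Deligne and Beauville (see [Be]).

Section 7 shows that every exponent in Theorem A is optimal. It also shows that improving the exponent in Theorem B would prove the Hodge conjecture for all smooth fourfolds in $\mathbb P^5$. We do not prove that conjecture, and we do not claim that our constants are optimal.

### Method

Differentiating period identities at a general point of a Hodge locus, and then using Taylor expansion and monodromy, is Otwinowska's strategy [Ot2, Proposition 1 and §3]. It builds on Voisin [Vo1]. Otwinowska first extracts a $k$-dimensional scheme from Gorenstein ideals and bounds its regularity, and this step limits her range.

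We avoid that step. From the tangent space of the locus we define a space $K$ of equations of degree $e$ by linear algebra. We show that the period identities persist when $f$ moves in the *square* of the ideal generated by $K$. Such deformations create no singularities on the zero set of $K$. Picard–Lefschetz theory therefore applies, whatever the dimension or singularities of that zero set.

Products of vector spaces of sections always mean linear spans of products.

## 2. Period identities persist along a linear space

Fix $f\in U_d$, with $d\ge3$, and $\lambda\in H^n(X_f,\mathbb C)$. Let $\Gamma$ be the tube in $Y\setminus X_f$ over a cycle with complex coefficients that is Poincaré dual to $\lambda$. For $g$ near $f$, set
$$\mu_j(g;\omega)=\int_\Gamma\frac{\omega}{g^j},\qquad \omega\in M_{jd}.$$
Up to a factor $\pm2\pi i$, this equals $\langle\lambda_g,\operatorname{Res}(\omega/g^j)\rangle$. The residue lies in $F^{n+1-j}$ [Vo3, §6.1], so
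$$\lambda_g\in F^p\quad\Longrightarrow\quad\mu_p(g;\cdot)=0. \tag{1}$$
We use (1) only when $p=1$ or $Y$ is a projective space. Differentiation in a direction $v\in R_d$ gives
$$\partial_v\mu_j(g;\omega)=-j\,\mu_{j+1}(g;v\omega). \tag{2}$$
This is the rule defining the $\mathcal D$-module structure in [Sch].

**Proposition 2.1.** *Let $p\ge1$, and let $B\subset R_{d-e}$ be a subspace such that*
$$B\cdot M_t=M_{t+d-e}\quad\text{for all }t\ge pd. \tag{3}$$
*If $\lambda\in F^p$, there is a subspace $K\subset R_e$ with*
$$\operatorname{codim}K\le c_p(\lambda)\dim B$$
*such that $\mu_1(f+u;\cdot)=0$ for all sufficiently small $u\in K^2R_{d-2e}$.*

*Proof.* Let $S$ be a component through $f$, of codimension $c_p(\lambda)$, of the reduced locus where $\lambda_g\in F^p$. At a smooth point $g\in S$, put
$$K_g=\{a\in R_e: aB\subset T_gS\}=\ker\bigl(R_e\to\operatorname{Hom}(B,R_d/T_gS)\bigr).$$
Its codimension is at most $c_p(\lambda)\dim B$. On a dense open subset $S^\circ\subset S$, the spaces $K_g$ form a holomorphic vector bundle.

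We claim that, for all $g\in S^\circ$ and $j\ge1$,
$$\mu_{p+j}\bigl(g;\,K_g^{2j-1}M_{(p+j)d-(2j-1)e}\bigr)=0. \tag{4}$$

Let $j\ge0$, and assume (4) for $j$ if $j\ge1$. Put $t=pd+j(d-2e)$, so that $t\ge pd$. Choose $\omega\in M_t$ and local holomorphic sections $a_1,\dots,a_{2j}$ of the bundle $(K_g)$. The function
$$g\longmapsto\mu_{p+j}\bigl(g;a_1(g)\cdots a_{2j}(g)\,\omega\bigr)$$
vanishes identically. For $j=0$ this is (1), and for $j\ge1$ it follows from (4).

Differentiate in a direction $v\in T_gS$. A term in which some $a_i$ is differentiated still contains $2j-1$ factors from $K_g$, so it vanishes by (4). By (2), what remains is
$$\mu_{p+j+1}(g;v\,a_1\cdots a_{2j}\,\omega)=0.$$
We may take $v=ab$ with $a\in K_g$ and $b\in B$. By (3), the functional $\mu_{p+j+1}(g;\cdot)$ therefore kills $K_g^{2j+1}M_{t+d-e}$. This is (4) for $j+1$, and the claim follows.

Now choose $g_i\in S^\circ$ tending to $f$. After passing to a subsequence, $K_{g_i}$ converges in the Grassmannian to a subspace $K$. By continuity, (4) holds for $(f,K)$ and every $j$.

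Let $u\in K^2R_{d-2e}$ be small and let $\omega\in M_{pd}$. The binomial series converges uniformly on $\Gamma$ and gives
$$\mu_p(f+u;\omega)=\sum_{j\ge0}\binom{-p}{j}\mu_{p+j}(f;u^j\omega).$$
Every term vanishes, by (1) or (4). Finally, $\mu_1(g;\omega')=\mu_p(g;g^{p-1}\omega')$ for $\omega'\in M_d$. ∎

## 3. From the linear space to a support

**Proposition 3.1.** *Assume $M_d\ne0$. Let $K\subset R_e$ be a subspace with common zero set $W\subset Y$, and put $L=K^2R_{d-2e}$. Suppose that $\mu_1(f+u;\cdot)=0$ for all small $u\in L$. Then $\lambda$ is supported on $X_f\cap W$ modulo $Y$.*

*Proof.* We may assume $K\ne0$. Let $A=f+L$, an affine space, and fix a nonzero $\omega\in M_d$.

*Step 1: the singular members of $A$.* Let
$$\Sigma=\{(y,g)\in Y\times A: g(y)=0,\ dg(y)=0\}.$$
At a point of $W$, every $g\in A$ has the same 1-jet as $f$. Since $X_f$ is smooth, no point of $\Sigma$ lies over $W$.

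Since $d-2e\ge1$, the space $L$ generates 1-jets and separates points on $Y\setminus W$. Hence $\Sigma$ is an affine bundle over $Y\setminus W$. It is smooth and irreducible of dimension $\dim A-1$. Its image $\Delta=A\setminus U_d$ is closed and irreducible.

Suppose that $\Delta$ is a hypersurface. The proper map $\Sigma\to\Delta$ is then étale over a general $g\in\Delta$. The tangent space to $\Sigma$ at $(y,g)$ is
$$\{(v,u)\in T_yY\oplus L: u(y)=0,\ du(y)+\operatorname{Hess}_y(g)v=0\}.$$
It follows that the Hessian is nondegenerate and that $T_g\Delta=\{u:u(y)=0\}$. This hyperplane determines $y$, because $L$ separates points.

Thus a general $g\in\Delta$ has exactly one singular point $y$, which is an ordinary node. Moreover $\omega(y)\ne0$, because $\Sigma$ is irreducible and dominates $Y$.

*Step 2: $\lambda$ is invariant under $\pi_1(A\setminus\Delta,f)$.* If $\Delta$ has codimension at least two, this group is trivial. Otherwise it is generated by meridians around points $g$ as in Step 1.

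Consider such a meridian, with vanishing cycle $\delta$. By the Picard–Lefschetz formula, it sends $\lambda$ to $\lambda\pm\langle\lambda,\delta\rangle\delta$. The multivalued holomorphic function $g'\mapsto\langle\lambda_{g'},\operatorname{Res}(\omega/g')\rangle$ vanishes near $f$, so all its branches vanish. Subtracting two branches gives
$$\langle\lambda,\delta\rangle\int_\delta\operatorname{Res}(\omega/g')=0$$
for $g'\in A\setminus\Delta$ near $g$.

The integral is not identically zero. To see this, take $g'=g-tu$ with $u\in L$ and $u(y)\ne0$. Choose local coordinates at $y$ in which $g/u=\sum_{i=0}^n z_i^2$, and write $\omega/u=\varphi\,dz_0\wedge\dots\wedge dz_n$. Then $\varphi(0)\ne0$. For small $t>0$, the cycle $\delta$ is the real sphere $\sum z_i^2=t$, and the integral is
$$\pm\tfrac12\operatorname{vol}(S^n)\,t^{(n-1)/2}\bigl(\varphi(0)+o(1)\bigr).$$
Hence $\langle\lambda,\delta\rangle=0$, and $\lambda$ is invariant.

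*Step 3: the support.* Let $\mathcal X=\{(y,g)\in Y\times A:g(y)=0\}$. Its open subset $\mathcal X'$ over $Y\setminus W$ is an affine bundle. At points over $W$, the map $\mathcal X\to A$ is smooth by Step 1. Thus $\mathcal X$ is smooth. Since $e<d$, we have $X_f\not\subset W$, so $\mathcal X'$ is dense.

Choose a smooth projective compactification $\overline{\mathcal X}$ of $\mathcal X$. By Step 2 and the global invariant cycle theorem [De1, 4.1.1], $\lambda$ is the restriction of a class $\Lambda\in H^n(\overline{\mathcal X},\mathbb C)$.

The class $\Lambda|_{\mathcal X'}$ lies in the weight $n$ part of $H^n(\mathcal X')\cong H^n(Y\setminus W)$. That part is the image of $H^n(Y)$ [De1, 3.2.17]. So $\Lambda|_{\mathcal X'}$ is the pullback of some $\eta\in H^n(Y,\mathbb C)$. Restricting to the fibre over $f$ gives $\lambda=\eta$ on $X_f\setminus W$. ∎

## 4. Proof of Theorem A

It remains to find a space $B$ of bounded dimension, and to bound $\dim(X_f\cap W)$.

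**Lemma 4.1.** *Put $\beta=(h+1)^{4h+5}$. Let $d\ge2h+2$ and $0\le m\le d$. There is a set of at most $\beta$ monomials of degree $m$ in $x_0,\dots,x_h$ such that every monomial of degree at least $m+d/2$ is divisible by one of them.*

*Proof.* Put $s=\lfloor d/(2h+2)\rfloor$, and write $m=qs+s'$ with $0\le s'<s$. Then $q\le4h+4$. Take all products $x_{i_0}^{s'}x_{i_1}^s\cdots x_{i_q}^s$. Any monomial of degree at least $d/2$ is divisible by some $x_i^s$. So the required factors can be removed one at a time. ∎

The $\mathbb C[x_0,\dots,x_h]$-module $\bigoplus_{t\ge0}M_t$ is generated in degrees at most some $t_0$. Apply Lemma 4.1 with $m=d-e$. For $d\ge\max(2t_0,2h+2)$, we obtain a space $B$ with $\dim B\le\beta$ that satisfies (3) for $p=1$.

**Lemma 4.2.** *Let $Y=\mathbb P^{2k+1}$, $d\ge2k+2$ and $(2k-1)d\ge8k+6$. Then (3) holds for $p=k$ with a space $B$ of dimension at most $2k+3$.*

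*Proof.* Put $m=d-e\le(d+2)/2$. Let $B$ be spanned by the $x_i^m$ and $(\sum x_i)^m$.

The ring $\mathbb C[x]/(x_0^m,\dots,x_{2k+1}^m)$ is the cohomology ring of $(\mathbb P^{m-1})^{2k+2}$. By hard Lefschetz, multiplication by $(\sum x_i)^m$ is onto in degree $s$ whenever
$$2s-m\ge(2k+2)(m-1).$$
Since $M_t=R_{t-2k-2}$, we need this for all $s\ge kd-2k-2+m$. That amounts to $(2k+1)m\le2kd-2k-2$, which follows from the hypotheses. ∎

**Lemma 4.3.** *Let $Z\subset Y$ be reduced, of pure dimension $s\le n$ and degree $D$. Vanishing on $Z$ imposes at least*
$$\sum_{i=0}^{\min(D-1,j)}\binom{j-i+s}{s}$$
*independent conditions on $R_j$. This number is at least $\binom{j+s}{s}$, and it equals $\binom{j+s+1}{s+1}$ if $D>j$.*

*Proof.* A general linear projection maps $Z$ onto a reduced hypersurface of degree $D$ in $\mathbb P^{s+1}$. The displayed number is the Hilbert function of that hypersurface. ∎

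**Proposition 4.4.** *Assume (3) and $M_d\ne0$. Let $\lfloor n/2\rfloor\le r\le n-1$. If $\lambda\in F^p$ and*
$$c_p(\lambda)\dim B<\binom{e+r+2}{r+2},$$
*then the conclusion of Theorem A holds.*

*Proof.* Take $K$ from Proposition 2.1. By Proposition 3.1, it suffices to show that $\dim(X_f\cap W)\le r$.

Otherwise $X_f\cap W$ contains an irreducible variety $Z$ of dimension $r+1>n/2$. By the Lefschetz hyperplane theorem, its class in $X_f$ is the restriction of an integral class on $Y$. Hence $d$ divides $\deg Z$, and so $\deg Z>e$. Lemma 4.3 now gives $\operatorname{codim}K\ge\binom{e+r+2}{r+2}$, a contradiction. ∎

**Proof of Theorem A.** Choose $d_0\ge\max(2t_0,2h+2)$ such that $M_d\ne0$ for $d\ge d_0$. Since $e+1\ge d/2$,
$$\binom{e+r+2}{r+2}>\frac{(d/2)^{r+2}}{(r+2)!}.$$
So Proposition 4.4 applies with $p=1$ and $\varepsilon=\bigl(\beta\,2^{n+1}(n+1)!\bigr)^{-1}$. ∎

## 5. Algebraic cycles

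**Proof of Theorem B.** Apply Theorem A with $r=k+1$. For the explicit bound, use Lemma 4.2 and Proposition 4.4 instead.

Let $\widetilde Z_i$ be resolutions of the components of the support, and let $m_i\le k+1$ be their dimensions. By [De2, 8.2.8], $\lambda$ lies in the image of the sum of the restriction and Gysin maps
$$H^{2k}(Y,\mathbb Q)\oplus\bigoplus_iH^{2m_i-2k}(\widetilde Z_i,\mathbb Q)(m_i-2k)\longrightarrow H^{2k}(X_f,\mathbb Q).$$
This is a morphism of polarizable Hodge structures, so $\lambda$ is the image of a Hodge class. The component on $Y$ is algebraic by assumption. The other components have degree at most $2$, so they are algebraic by the Lefschetz $(1,1)$ theorem.

For fourfolds in $\mathbb P^5$, only $H^4$ is in question, and
$$32\binom{e+5}5\ge\frac{d(d+2)(d+4)(d+6)(d+8)}{120}>\binom{d+5}5=\dim U_d.$$
Thus a non-algebraic Hodge class has $c_2(\lambda)>\dim U_d/224$. There are countably many Hodge loci, which gives the last assertion. ∎

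**Proof of Corollary C.** For (1), apply Theorem A with $r=n-1$ to a basis. Classes of positive degree from $\mathbb P^{n+1}$ are supported on a hyperplane section.

For (2), Theorem A gives a proper closed subset $Z\subset X_f$ and $\eta\in H^n(Y)$ such that $\lambda-\eta$ is Poincaré dual to a cycle in $Z$. Vanishing classes are primitive, so the Hodge–Riemann relations give
$$\langle\lambda,\lambda-\eta\rangle=\langle\lambda,\lambda\rangle\ne0.$$
Hence $\lambda$ has nonzero restriction to every hypersurface section of $X_f$ containing $Z$. For $m\gg0$, the normal function of $\lambda$ is singular at any member of $|\mathcal O_{X_f}(m)|$ on which $\lambda$ restricts nontrivially [BFNP, §5]. ∎

**Proof of Theorem D.** Let $\mathcal H$ be the analytic space of pairs $(f,\lambda)$ with $\lambda$ a rational Hodge class. Let $\mathcal S$ be an irreducible component whose image has codimension at most $\varepsilon d^{k+2}$. By Theorem A with $r=k$, every point of $\mathcal S$ has the form
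$$\Bigl(f,\ \eta+\sum q_i[Z_i]\Bigr), \tag{5}$$
where $\eta$ is a Hodge class on $Y$, $q_i\in\mathbb Q$, and the $Z_i$ are the $k$-dimensional components of $X_f\cap W$. Their total degree is bounded by some $D=D(Y,d)$, since the pairs $(f,K)$ form a family of finite type.

Consider the relative Chow varieties of tuples $(f,Z_1,\dots,Z_s)$, where the $Z_i$ are nonzero effective $k$-cycles on $X_f$ of total degree at most $D$. They are proper over $U_d$ and have finitely many irreducible components $\mathcal C$.

Cycle classes are locally constant in these families. So for each choice of $(\mathcal C,\eta,q_1,\dots,q_s)$, formula (5) defines a proper holomorphic map $\mathcal C\to\mathcal H$. Its image is closed, analytic and irreducible.

Countably many such images cover $\mathcal S$. By Baire's theorem, one of them contains $\mathcal S$, and therefore equals it. Thus the image of $\mathcal S$ in $U_d$ is the image of one of the finitely many $\mathcal C$.

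For $\mathbb P^3$ and $d\ge14$, Lemma 4.2 gives $\dim B\le5$. Since $\binom{e+3}3>d^3/48$, Proposition 4.4 applies in codimension at most $d^3/240$. ∎

**Proof of Theorem E.** The constants $C_1,C_2$ below depend only on $Y\subset\mathbb P^h$. Propositions 2.1 and 3.1 give a support $X_f\cap W$ with
$$\operatorname{codim}K\le\beta b\,d^p/p!.$$
For $C$ large, this is less than $\binom{e+p+1}{p+1}$. By Lemma 4.3, the support has dimension at most $p$, and its $p$-dimensional part has degree $D'\le e$. The same lemma then gives $\frac{D'}2(e/2)^p\le\beta b\,d^p$, so $D'\le C_1b$.

If $n>2p$, the support has no homology in degree $n$. Then $\lambda$ comes from $Y$, which is impossible for a nonzero vanishing class. Hence $n=2p$.

To sharpen the degree bound, let $S$ be a largest component at $f$ of the locus where $\lambda_g\in F^p$. Let $S_D$ be the set of $g$ near $f$ for which $\lambda_g$ is, modulo $H^n(Y)$, a combination of subvarieties of total degree at most $D$. This condition is open and closed on the Chow varieties above, so $S_D$ is closed and analytic by properness.

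The first part of the proof applies at every point of $S$. So the least $D$ with $S\subset S_D$ satisfies $1\le D\le C_1b$. By minimality, a general member of $S$ contains a reduced subscheme of pure dimension $p$ and degree exactly $D$.

Such subschemes of $\mathbb P^h$ depend on at most $(h-p)\binom{D+p+1}{p+1}$ parameters. Indeed, given an irreducible family of them, fix $h-p$ general projections to $\mathbb P^{p+1}$. A general member is a union of components of the intersection of the cones over its images. So these $h-p$ hypersurfaces of degree $D$ determine it up to finitely many choices.

By Lemma 4.3, each such subscheme imposes at least $D(d-D)^p/p!$ conditions on $R_d$. Comparing with $\operatorname{codim}S$ gives
$$b\ge D\bigl((1-D/d)^p-C_2(D/d)^p\bigr).$$
Since $D/d\le C_1/C$, we get $D\le(1+\theta)b$ for large $C$. Finally, $f\in S\subset S_D$. ∎

## 6. Big monodromy

Let $Y=\mathbb P^{n+1}$, and let $Q=\mathbb C[x_0,\dots,x_{n+1}]/J$ be the Jacobian ring of $f$. Put $t=d-n-2$ and $\sigma=(n+2)(d-2)$. We use the following facts [Vo3, §§6.1–6.2].

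- The pairings $Q_i\times Q_{\sigma-i}\to Q_\sigma\cong\mathbb C$ are perfect.
- Residues identify $H^{n,0}$ with $Q_t=R_t$, and $H^{n-1,1}_{\rm prim}$ with $Q_{t+d}$.
- The infinitesimal period map $Q_t\to Q_{t+d}$ in the direction $g\in R_d$ is multiplication by $g$, up to a nonzero constant.

**Lemma 6.1.** *For every $\alpha>0$ there is $\alpha'>0$ such that the following holds for large $d$. Let $T\subset R_d$ have codimension at most $\alpha'd^{n+1}$. Let $\pi$ be an idempotent endomorphism of $R_t$, and let $\pi'$ be an endomorphism of $Q_{t+d}$. Suppose that*
$$\pi'(gu)=g\,\pi(u)\qquad\text{for all }g\in T,\ u\in R_t.$$
*Then $\pi$ or $1-\pi$ has rank at most $\alpha d^{n+1}$.*

*Proof.* Fix $0<\kappa\le1/4$ so small that $m=\lfloor\kappa d\rfloor$ satisfies $(n+2)\dim R_m\le\alpha d^{n+1}$ for large $d$. Put $\nu=\lfloor d/(4n+8)\rfloor$.

Let $B_1\subset R_\nu$ be spanned by the monomials $x_i^{\nu-1}x_j$. Let $B_2\subset R_{d-m-\nu}$ be spanned by the monomials of Lemma 4.1. The dimension of $B_1B_2$ is bounded independently of $d$. So for $\alpha'$ small, there is a nonzero $a\in R_m$ with $aB_1B_2\subset T$.

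For $b,b'\in B_1$ and $u\in R_{t-\nu}$, the hypothesis shows that $B_2$ annihilates
$$w=a\bigl(b\,\pi(b'u)-b'\pi(bu)\bigr)\in Q_{t+\nu+m}.$$
Since $\sigma-t-d=nd-n-2\ge d/2$, the space $B_2$ generates all forms of the complementary degree $\sigma-t-\nu-m$. By duality, $w=0$.

Put $t'=\sigma-t-m$, so that $t'\ge d$. Define
$$\Psi:R_t\times R_{t'}\to Q_\sigma,\qquad\Psi(u,v)=a\,\pi(u)\,v.$$
We have shown that $\Psi(b'u,bv)=\Psi(bu,b'v)$. In other words, factors from $B_1$ can be exchanged between the two arguments.

Single variables can then be exchanged too. Let $u,v$ be monomials of degrees $t-1$ and $t'-1$. Then $u$ is divisible by some $x_l^{2\nu}$, and $v$ by some $x_{l'}^\nu$. Start from $(x_iu,x_jv)$ and make three exchanges, where the left factor is taken from the first argument:
$$x_l^\nu\leftrightarrow x_{l'}^\nu,\qquad x_l^{\nu-1}x_i\leftrightarrow x_l^{\nu-1}x_j,\qquad x_{l'}^\nu\leftrightarrow x_l^\nu.$$
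The result is $(x_ju,x_iv)$.

It follows that $\Psi(u,v)=\phi(uv)$ for a linear map $\phi:R_{\sigma-m}\to Q_\sigma$. This map kills $R_tJ_{t'}=J_{\sigma-m}$. By duality it is multiplication by some $a'\in R_m$. Hence
$$a\,\pi(u)-a'u\in J_{t+m}\qquad\text{for all }u\in R_t.$$

Now $\dim J_{t+m}\le(n+2)\dim R_m\le\alpha d^{n+1}$. So $a\pi(u)=a'u$ holds as an identity of polynomials on a subspace of codimension at most $\alpha d^{n+1}$. If both ranks exceeded this number, that subspace would meet both $\ker\pi$ and $\operatorname{im}\pi$ nontrivially. We would get both $a'=0$ and $a'=a$, a contradiction. ∎

**Proof of Theorem F.** Take $f$ to be a smooth, Hodge generic point of $S$. We use two standard facts.

- The connected algebraic monodromy group is a semisimple normal subgroup of the Mumford–Tate group [An].
- The Hodge filtrations at nearby points of $S$ lie in one orbit of its complex points [GGK, III.A].

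In particular, this group preserves the decomposition $H^n=N\oplus V$ into sub-Hodge structures. Here $V$ is primitive, $V^{n,0}=H^{n,0}$ and $\dim V\le d^{n+1}$.

Let $\Theta$ act on $V^{p,n-p}$ by $p$. It normalizes the monodromy Lie algebra in $\operatorname{End}V_{\mathbb C}$. Let $\mathfrak g$ be the sum of the simple ideals on which it acts nontrivially, and let $G$ be the corresponding connected group. Then $G$ is stable under complex conjugation. The other ideals preserve the Hodge filtration, so
$$F^\bullet V_s=\gamma(s)F^\bullet V_f$$
for a holomorphic germ $\gamma:(S,f)\to(G,1)$.

Derivations of $\mathfrak g$ are inner. So $\Theta$ is the sum of a semisimple element of $\mathfrak g$ and a semisimple operator commuting with $\mathfrak g$. Thus $V_{\mathbb C}$ is a direct sum of irreducible $G$-modules, each graded by Hodge type.

Put $\rho=\frac\varepsilon2d^{n+1}$ and take $\varepsilon'\le\varepsilon/2$. Since $V\cap N=0$, Theorem A with $r=n-1$ gives:

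$(*)$ *For nonzero $\lambda\in F^1V_{\mathbb C}$, the germ $\{s:\gamma(s)^{-1}\lambda\in F^1\}$ has codimension greater than $\rho$ in $S$.*

*Step 1: $V_{\mathbb C}$ is irreducible.* Let $V_1$ be a nonzero graded $G$-submodule. By $(*)$, its conjugate is not contained in $F^1$. So there is a nonzero $\lambda\in V_1^{n,0}$.

The condition $\gamma(s)^{-1}\lambda\in F^1$ consists of $\dim V_1^{0,n}$ equations. Hence $\dim V_1^{0,n}>\rho$. Applying this to the conjugate gives $\dim V_1^{n,0}>\rho$.

Suppose there were two graded summands. Projection onto one of them, extended by zero on $N$, would commute with the infinitesimal period map along $T_fS$. On $H^{n,0}$, both its rank and its corank would exceed $\rho$. This contradicts Lemma 6.1 with $\alpha=\varepsilon/2$, once $\varepsilon'\le\alpha'$.

*Step 2: $\mathfrak g$ is simple.* Otherwise $V_{\mathbb C}=V'\otimes V''$ and locally $\gamma=\gamma'\otimes\gamma''$. Both factors are nontrivially graded, and we may assume $\dim V''\le d^{(n+1)/2}$.

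Choose $v''\ne0$ in the top graded piece of $V''$. Then $V'\otimes v''\subset F^1$. The condition $\gamma''(s)^{-1}v''\in\mathbb Cv''$ consists of fewer than $\dim V''$ equations, and it keeps every $v'\otimes v''$ in $F^1$. This contradicts $(*)$ for large $d$.

*Step 3: the representation is standard.* The stabilizer of the Hodge filtration in $G$ is parabolic. So $V^{n,0}$ contains a highest weight vector $\lambda$. Let $O$ be the orbit of $[\lambda]$ in $\mathbb P(V_{\mathbb C})$. The condition $\gamma(s)^{-1}[\lambda]=[\lambda]$ consists of $\dim O$ equations, so $(*)$ gives
$$\dim\mathfrak g\ge\dim O>\rho\ge\tfrac\varepsilon2\dim V. \tag{6}$$
For large $d$, the algebra $\mathfrak g$ is therefore classical of large rank $\ell$, and $\dim V$ is at most a fixed multiple of $\ell^2$.

By Weyl's dimension formula, adding a dominant weight to a highest weight does not decrease the dimension. Apart from $\varpi_1,\varpi_2$ and their duals, the fundamental representations have dimension at least a fixed positive multiple of $\ell^3$. So only $\varpi_1,\varpi_2$ and their duals can occur in the highest weight of $V_{\mathbb C}$.

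Consequently $O$ parametrizes flags of subspaces of dimension or codimension at most two in the standard representation. Its dimension is at most a fixed multiple of $\ell$. By (6), the same holds for $\dim V$.

The representations with highest weights $\varpi_2$, $2\varpi_1$, and, in type $A$, $\varpi_1+\varpi_\ell$ have dimension at least $\ell^2/2$. So do their duals. Hence $V_{\mathbb C}$ is the standard representation or its dual. Since $\mathfrak g$ preserves the intersection form, it equals $\mathfrak{so}(V_{\mathbb C})$ or $\mathfrak{sp}(V_{\mathbb C})$. ∎

The space $N$ stays in $F^1$ along $S$, so Theorem A also applies to it. If $\operatorname{codim}S\le\varepsilon'd^{\lfloor n/2\rfloor+2}$, then $N=0$ for $n$ odd, and $N$ is spanned by algebraic classes for $n$ even.

## 7. The exponents

**Proposition 7.1.** *Let $Y=\mathbb P^{n+1}$.*

1. *Let $d\ge n+2$ and $\lfloor n/2\rfloor\le r\le n-1$. There is a class $\lambda\in F^1$ on some $X_f$ with $c_1(\lambda)\le\binom{d+r+2}{r+2}$ that is not supported modulo $Y$ in dimension $r$.*
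2. *Suppose that the Hodge conjecture fails for some smooth hypersurface in $\mathbb P^5$. Then for every $n=2k\ge4$ and infinitely many $d$, some $X_f$ has a non-algebraic Hodge class with $c_k(\lambda)\le\binom{d+k+3}{k+3}$.*

*Proof.* Let $X'=\{f(x)=0\}\subset\mathbb P^{m+1}$ be smooth of degree $d\ge2$. The hypersurface
$$X=\{f(x)+y^d+yz^{d-1}=0\}\subset\mathbb P^{m+3}$$
is smooth, and its section $y=0$ is the cone over $X'$.

Let $b:\widetilde X\to X$ be the blow-up of the vertex, with exceptional divisor $E\cong\mathbb P^{m+1}$. The strict transform $j:P\hookrightarrow\widetilde X$ of the cone is a $\mathbb P^1$-bundle $q:P\to X'$. Its normal bundle has degree $1-d$ on the fibres. Define
$$\tau=b_*j_*q^*:H^m(X')\to H^{m+2}(X).$$
The image of $b^*b_*-\mathrm{id}$ is spanned by classes of linear subspaces of $E$. Therefore
$$q_*j^*b^*\tau(\alpha)\equiv(1-d)\alpha$$
modulo the span of algebraic classes. So $\tau$ preserves non-algebraicity, and it is injective on $H^{i,m-i}$ for $2i\ne m$.

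Iterate the construction $s$ times. We obtain a class $\lambda=\tau^s(\alpha)$ on a hypersurface of dimension $n=m+2s$. It is supported on the section $Z$ by the linear space $\{y_1=\dots=y_s=0\}\cong\mathbb P^{m+s+1}$.

The equations with the same restriction to this linear space form a family of codimension $\binom{d+m+s+1}{m+s+1}$. All its members contain $Z$. Along this family, $\lambda$ is the Gysin image of a fixed class on a resolution of $Z$, so it keeps its Hodge type.

For (1), take $m=2r+2-n$ and $s=n-r-1$, and let $\alpha\ne0$ have type $(m,0)$. Then $\lambda\ne0$ has type $(r+1,n-r-1)$. Classes supported modulo $Y$ in dimension $r$ involve only types $(i,i')$ with $i,i'\ge n-r$.

For (2), pull back the given class by general finite self-maps of $\mathbb P^5$. This gives non-algebraic Hodge classes on smooth fourfolds of infinitely many degrees. Now take $m=4$ and $s=k-2$. ∎
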